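\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{\bf Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Higher eigenvalues of non-orientable surfaces]{On higher Laplace eigenvalues of surfaces: the non-orientable case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the suprema of the second and third positive Laplace eigenvalues over all metrics of unit area on the Klein bottle. They are $24\pi$ and $32\pi$. More generally, on the connected sum of $h$ projective planes we prove $\lambda_k\cdot\mathrm{Area}\le 8\pi k+4\pi h$ for $k\le3$, which is sharp whenever $h\le k$. The test functions come from isotropic Willmore surfaces in $S^4$ invariant under an anti-holomorphic involution. We also obtain an explicit bound for all $k$ and $h$, and show that the supremum of the $k$-th eigenvalue is asymptotic to $8\pi k$ for every $h$.
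\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the isoperimetric problem for Laplace eigenvalues on non-orientable surfaces. For a metric $g$ on a closed surface $M$, let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the Laplacian. The problem is to find
\[
\Lambda_k(M)=\sup_g\ \lambda_k(M,g)\,\mathrm{Area}(M,g).
\]
We write $N_h$ for the connected sum of $h$ projective planes, and $\K=N_2$ for the Klein bottle.

The answer is known for all $k$ on two surfaces. The formula $\Lambda_k(S^2)=8\pi k$ is due to Hersch \cite{He} for $k=1$, to Nadirashvili \cite{Na} and Petrides \cite{Pe} for $k=2$, to Nadirashvili and Sire \cite{NS} for $k=3$, and to Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP1} in general. The formula $\Lambda_k(\R P^2)=8\pi k+4\pi$ is due to Li and Yau \cite{LY} for $k=1$, to Nadirashvili and Penskoi \cite{NP} for $k=2$, and to Karpukhin \cite{Ka2} in general. Both general proofs use properties of harmonic two-spheres which have no counterpart in higher genus.

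As far as we know, no value $\Lambda_k$ with $k\geq2$ has been determined on any other surface. On the Klein bottle one knows $\Lambda_1(\K)\approx13.365\pi$ \cite{JNP,EGJ,CKM}. For the higher eigenvalues there is the estimate
\begin{equation}\label{eq-old}
\Lambda_k(N_h)\le16\pi k\left\lfloor\tfrac{h+2}{2}\right\rfloor
\end{equation}
of \cite{Ka1,KNPP2}, an explicit form of the bounds going back to Yang--Yau \cite{YY} and Korevaar \cite{Ko}. For $k=2$ there is also an estimate by four times the conformal area \cite{EG}. By the Li--Yau inequality, it cannot give a bound for $\Lambda_2(\K)$ below $2\Lambda_1(\K)>26\pi$. Our main result (Theorem \ref{thm-klein}) is
\[
\Lambda_2(\K)=24\pi,\qquad \Lambda_3(\K)=32\pi,\qquad \Lambda_3(N_3)=36\pi .
\]

The starting point is an idea from the work of Dorfmeister and Wang \cite{DW} on Willmore surfaces. They describe a non-orientable surface by holomorphic data on its orientation cover. The data are not invariant under the deck transformation $\mu$, but satisfy a twisted reality condition, and this is enough to make the resulting map invariant. In this way they construct isotropic Willmore surfaces $\R P^2\to S^4$. We use a linear form of such a condition, a lift of $\mu$ to a line bundle with square $-1$. It gives many invariant isotropic maps into $S^4$ on every non-orientable surface, and no loop groups are needed.

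A second step makes these maps useful for higher eigenvalues. We give the line bundle constant curvature with respect to $g$, and we do not normalize the maps to have unit length. The bound on the Rayleigh quotient survives, while the orthogonality conditions become quadratic equations which can be solved by linear algebra.

In Section 2 we recall the known lower bound and construct the line bundles. Section 3 contains the estimate for the test functions.

In Section 4 we prove $\Lambda_k(N_h)\le8\pi k+4\pi h$ for $k\le3$ and all $h$, and deduce the main result. We expect $\Lambda_k(N_h)=8\pi k+4\pi h$ for all $k\geq h$, but we do not prove this for $k\geq4$.

Section 5 gives two results for arbitrary $k$. The first is an explicit bound which implies $\Lambda_1(N_h)\le2\pi h+O(\sqrt h)$, where \eqref{eq-old} gives $8\pi h+O(1)$. The second is $\Lambda_k(N_h)=8\pi k+O(\sqrt{k\log k})$ for fixed $h$. The linear algebra needed in Section 4 is proved in an appendix.

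{\em In what follows $M=N_h$ with $h\geq1$, and $g$ is a smooth metric on $M$ of area $A$. The orientation cover $\Sigma$ is a connected Riemann surface of genus $h-1$ with an anti-holomorphic deck transformation $\mu$. It carries the lifted metric. Functions on $M$ are identified with $\mu$-invariant functions on $\Sigma$. Integrals with no domain indicated are over $\Sigma$, and $\Delta=\operatorname{div}\operatorname{grad}$.}

\section{Review of eigenvalue bounds and line bundles}

This section collects standard material, with proofs in the form in which it will be used.

\subsection{The lower bound}

The following gluing construction is well known, compare \cite{CE}.

\begin{lemma}\label{lem-lower}
If $k\geq h$, then $\Lambda_k(N_h)\geq8\pi k+4\pi h$.
\end{lemma}

\begin{proof}
Take $h$ round projective planes of area $12\pi$ and $k-h$ round spheres of area $8\pi$. Each has $\lambda_1=1$. After an arbitrarily small uniform change of the metrics, each is flat near two chosen points. Join the $k$ surfaces in a chain by removing discs of radius $\varepsilon$ around such points and identifying the boundary circles. This gives a continuous metric on $N_h$.

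By Neumann bracketing, its $k$-th eigenvalue is at least the smallest positive Neumann eigenvalue of the $k$ perforated pieces. As $\varepsilon\to0$, the Neumann eigenvalues of each piece converge to the eigenvalues of the corresponding closed surface \cite{RT}. Since eigenvalues and area are continuous under uniform convergence of metrics, the claim follows by smoothing.
\end{proof}

\subsection{Line bundles with anti-holomorphic symmetry}

Hermitian products are linear in the first argument.

\begin{definition}
A \emph{quaternionic structure} on a Hermitian line bundle $L\to\Sigma$ is a fibrewise anti-linear isometry $\hat\mu:L\to L$ which covers $\mu$ and satisfies $\hat\mu^2=-1$.
\end{definition}

It acts on sections by $(Js)(x)=\hat\mu(s(\mu(x)))$. The map $J$ is anti-linear, and
\begin{equation}\label{eq-J}
J^2=-1,\qquad \langle s,t\rangle\circ\mu=\langle Jt,Js\rangle .
\end{equation}
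Such bundles are classical in the theory of real curves, see \cite{GH}.

\begin{proposition}\label{prop-bundle}
Let $n\geq2$ be an integer, and set
\begin{equation}\label{eq-db}
d=2n+h-2,\qquad b=\frac{\pi d}{A}.
\end{equation}
\begin{enumerate}
\item There is a Hermitian line bundle $L\to\Sigma$ of degree $d$, with a quaternionic structure $\hat\mu$ and a $\hat\mu$-invariant unitary connection $\nabla$ whose curvature $R$ satisfies $iR=b\,\dd A$.
\item For any such data, the space $H^0(L)$ of sections with $\nabla^{0,1}s=0$ contains a $J$-invariant subspace $V$ of complex dimension $2n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Immerse $M$ in $\R^3$. The Gauss map $\nu:\Sigma\to S^2=\C P^1$ satisfies $\nu\circ\mu=-\nu$ and has degree $\chi(\Sigma)/2=2-h$. The map $(z_1,z_2)\mapsto(-\bar z_2,\bar z_1)$ lifts the antipodal map to the tautological bundle and has square $-1$. Pulling back by $\nu$, we obtain a line bundle with a quaternionic structure and with degree congruent to $h$ modulo $2$.

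For any Hermitian line bundle $L_0$, the bundle $L_0\otimes\overline{\mu^*L_0}$ has degree $2\deg L_0$. Exchanging its factors gives an anti-linear isometric lift of $\mu$ with square $+1$. Tensoring with such a bundle, we reach degree $d$.

Averaging gives an invariant unitary connection $\nabla_0$. Its curvature satisfies $\mu^*(iR_0)=-iR_0$. Hence $iR_0=f\,\dd A$ with $f\circ\mu=f$ and $\int f=2\pi d=\int b$. Choose an invariant function $w$ with $\Delta w=b-f$. Since $\mu^*({*\dd w})=-{*\dd w}$, the connection $\nabla=\nabla_0-i\,{*\dd w}$ is invariant, and it has the required curvature.

(2) The operator $\nabla^{0,1}$ defines a holomorphic structure on $L$. As $\mu$ is anti-holomorphic and $\hat\mu$ is anti-linear, $J$ preserves $H^0(L)$. So $H^0(L)$ is a quaternionic vector space. By Riemann--Roch its complex dimension is at least $d+1-(h-1)=2n$.
\end{proof}

\section{Test functions with orientation reversing symmetry}

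Let $L$ and $\nabla$ be as in Proposition \ref{prop-bundle}. We first compute the Dirichlet integral of the products of holomorphic sections. Then we show that their $\mu$-invariant part carries half of the squared norm and at most half of the Dirichlet integral. Matrices are given the Hilbert--Schmidt norm.

\subsection{An integral identity}

For $s_1,\dots,s_N\in H^0(L)$ set
\[
U=\big(\langle s_p,s_q\rangle\big)_{1\le p,q\le N},\qquad \rho=\tr U=\sum_p|s_p|^2 .
\]

\begin{lemma}\label{lem-identity}
We have $|U|^2=\rho^2$ and
\begin{equation}\label{eq-identity}
\int|\dd U|^2=2b\int\rho^2-\int|\dd\rho|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first statement holds because $L$ has rank one. In a positively oriented orthonormal frame $e_1,e_2$, a holomorphic section satisfies $\nabla_2s=i\nabla_1s$. Therefore
\[
e_1\langle s,t\rangle=\langle\nabla_1s,t\rangle+\langle s,\nabla_1t\rangle,\qquad
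e_2\langle s,t\rangle=i\langle\nabla_1s,t\rangle-i\langle s,\nabla_1t\rangle ,
\]
and so $|\dd\langle s,t\rangle|^2=|\nabla s|^2|t|^2+|s|^2|\nabla t|^2$. Summation gives $|\dd U|^2=2\rho\sum_p|\nabla s_p|^2$.

The same relation gives the Bochner formula $\nabla^*\nabla s=iR(e_1,e_2)s=bs$. Hence $\frac12\Delta\rho=\sum_p|\nabla s_p|^2-b\rho$. It follows that $|\dd U|^2=\rho\Delta\rho+2b\rho^2$, and we integrate by parts.
\end{proof}

\subsection{Descending to the non-orientable surface}

Call a tuple $(s_1,\dots,s_{2r})$ \emph{adapted} if $s_{2j}=Js_{2j-1}$ for all $j$.

\begin{proposition}\label{prop-even}
For an adapted tuple in $H^0(L)$ set $P=\frac12(U+U\circ\mu)$. Then $\rho$ and $P$ are $\mu$-invariant, $\tr P=\rho$, and
\begin{equation}\label{eq-even}
|P|^2=\frac12\rho^2,\qquad \int|\dd P|^2\le b\int\rho^2-\frac12\int|\dd\rho|^2 .
\end{equation}
\end{proposition}

\begin{proof}
In a local unit frame of $L$, the tuple is a column vector $\psi$ of functions, and $U=\psi\psi^*$. By \eqref{eq-J},
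\[
U\circ\mu=\xi\xi^*,\qquad \xi=(\bar\psi_2,-\bar\psi_1,\dots,\bar\psi_{2r},-\bar\psi_{2r-1})^t .
\]
We have $|\xi|=|\psi|$ and $\xi^*\psi=0$. This proves everything except the inequality.

Let a prime denote the derivative in a tangent direction. Using $\xi^*\psi=0$ and its derivative, we find
\[
\tr\big(U'\,(U\circ\mu)'\big)=2\operatorname{Re}\big((\psi^*\xi')(\xi^*\psi')\big)=-2|\xi^*\psi'|^2\le0 .
\]
Thus $|\dd P|^2\le\frac14\big(|\dd U|^2+|\dd(U\circ\mu)|^2\big)$. Since $\mu$ is an isometry, $\int|\dd P|^2\le\frac12\int|\dd U|^2$. Now apply \eqref{eq-identity}.
\end{proof}

\begin{corollary}\label{cor-F}
For an adapted tuple $(s_1,\dots,s_4)$ in $H^0(L)$, the $\mu$-invariant matrix function $F=P-\frac{\rho}{4}I_4$ satisfies $|F|^2=\frac14\rho^2$ and
\begin{equation}\label{eq-F}
\int|\dd F|^2\le4b\int|F|^2-\frac34\int|\dd\rho|^2 .
\end{equation}
\end{corollary}

\begin{proof}
As $F$ is the trace-free part of $P$, we have $|F|^2=|P|^2-\frac14\rho^2$ and $|\dd F|^2=|\dd P|^2-\frac14|\dd\rho|^2$. Insert \eqref{eq-even}.
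\end{proof}

\begin{remark}
The values of $F$ lie in the five-dimensional space of trace-free quaternionic Hermitian $2\times2$ matrices. The normalized map $y=2F/\rho$ into $S^4$ is the twistor projection \cite{Br} of the curve $[s_1:s_2:s_3:s_4]$ in $\C P^3$. When non-constant, it is a possibly branched isotropic Willmore surface with $y\circ\mu=y$. For $h=1$ these are the surfaces studied in Section 5 of \cite{DW}.
\end{remark}

\begin{example}
On $\R P^2$ with curvature one, take $n=2$. Then $A=2\pi$, $d=3$ and $4b=6=\lambda_1$. An orthonormal basis of $H^0(L)$ has constant $\rho$ and defines the twisted cubic. Here $y$ is the Veronese surface, and equality holds in \eqref{eq-F}.
\end{example}

\section{The second and third eigenvalues of non-orientable surfaces}

We now choose the sections so that $F$ is orthogonal to the lower eigenfunctions. This gives an upper bound in every genus, which we then compare with Lemma \ref{lem-lower}.

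\subsection{The choice of sections}

Let $V$ be a complex vector space with an anti-linear map $J$ satisfying $J^2=-1$. Call a Hermitian form $T$ on $V$ \emph{compatible} if $T(Js,Jt)=T(t,s)$. Such a form satisfies
\begin{equation}\label{eq-compatible}
T(s,Js)=0,\qquad T(Js,Js)=T(s,s),
\end{equation}
and the $T$-orthogonal complement of a $J$-invariant subspace is $J$-invariant. In particular, if $T$ is positive definite, every $J$-invariant subspace has an adapted $T$-orthonormal basis.

\begin{proposition}\label{prop-linear}
Let $k\in\{1,2,3\}$ and $\dim_\C V=2k+2$. Let $T_0,\dots,T_{k-1}$ be compatible Hermitian forms on $V$, with $T_0$ positive definite. Then there is a $J$-invariant subspace $W\subset V$ of complex dimension $4$ on which each $T_j$ is a real multiple of $T_0$.
\end{proposition}

The proof is given in Appendix A. The analogous statement for complex Hermitian forms is a theorem of Li, Poon and Sze \cite{LPS} on higher rank numerical ranges.

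\subsection{The upper bound}

\begin{theorem}\label{thm-upper}
For every metric on $N_h$ and for $k\in\{1,2,3\}$,
\begin{equation}\label{eq-upper}
\lambda_kA\le8\pi k+4\pi h .
\end{equation}
The inequality is strict if $h\geq2$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop-bundle} with $n=k+1$, so that $d=2k+h$. Let $\varphi_0=1,\varphi_1,\dots,\varphi_{k-1}$ be orthogonal real eigenfunctions on $M$ for $\lambda_0,\dots,\lambda_{k-1}$. By \eqref{eq-J}, the forms
\[
T_j(s,t)=\int\varphi_j\langle s,t\rangle
\]
on $V$ are compatible. Take $W$ from Proposition \ref{prop-linear}, and form $F$ from an adapted $T_0$-orthonormal basis $(s_1,\dots,s_4)$ of $W$. The matrix
\[
\int\varphi_jP=\int\varphi_jU=\big(T_j(s_p,s_q)\big)_{p,q}
\]
is a multiple of $I_4$, so its trace-free part $\int\varphi_jF$ vanishes. Hence the real and imaginary parts of the entries of $F$ are functions on $M$ orthogonal to $\varphi_0,\dots,\varphi_{k-1}$. By \eqref{eq-F},
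\begin{equation}\label{eq-rayleigh}
\lambda_k\int|F|^2\le\int|\dd F|^2\le4b\int|F|^2-\frac34\int|\dd\rho|^2 .
\end{equation}
Since $F\not\equiv0$, we obtain $\lambda_kA\le4bA=4\pi d$. This is \eqref{eq-upper}.

Suppose now that $h\geq2$ and that equality holds. By \eqref{eq-rayleigh}, $\rho$ is constant, and we rescale the sections so that $\rho=1$. As $b_1(M)=h-1>0$, there is a non-zero real harmonic $1$-form on $M$. The Hodge star of its lift is a harmonic form $\theta$ on $\Sigma$ with $\mu^*\theta=-\theta$. Scale $\theta$ so that one of its periods is not in $2\pi\mathbb Z$.

The connection $\nabla+i\theta$ is invariant and has the same curvature as $\nabla$. Repeating the argument with it, we get linearly independent sections $t_1,\dots,t_4$, holomorphic for $\nabla+i\theta$, with $\sum|t_p|^2=1$. On the universal cover write $\theta=\dd\tau$. The sections $e^{i\tau}t_p$ are holomorphic for $\nabla$.

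In a local holomorphic frame, $s_p$ and $e^{i\tau}t_p$ are given by holomorphic functions $f_p$ and $\tilde f_p$ with $\sum|f_p|^2=\sum|\tilde f_p|^2$. Polarization gives
\[
\sum_pf_p(z)\overline{f_p(w)}=\sum_p\tilde f_p(z)\overline{\tilde f_p(w)} .
\]
By linear independence, the vectors $(\tilde f_p(w))_p$ span $\C^4$ as $w$ varies. So $\tilde f_1$ is a linear combination of the $f_p$ with constant coefficients. By analytic continuation, $e^{i\tau}t_1$ is then single-valued on $\Sigma$. Since $t_1\not\equiv0$, all periods of $\theta$ lie in $2\pi\mathbb Z$, a contradiction.
\end{proof}

\subsection{The Klein bottle and the surface $N_3$}

\begin{theorem}\label{thm-klein}
We have
\[
\Lambda_2(\K)=24\pi,\qquad\Lambda_3(\K)=32\pi,\qquad\Lambda_3(N_3)=36\pi .
\]
None of these suprema is attained by a smooth metric.
\end{theorem}

\begin{proof}
Combine Lemma \ref{lem-lower} and Theorem \ref{thm-upper} for $(h,k)=(2,2)$, $(2,3)$ and $(3,3)$.
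\end{proof}

\begin{remark}\
\begin{enumerate}
\item The value $\Lambda_2(\K)$ is approached by letting the Klein bottle split into two equal round projective planes. It is larger than $\Lambda_1(\K)+8\pi$, the value obtained by attaching a sphere to the maximizer of $\lambda_1$.
\item For $h=1$ we recover $\Lambda_2(\R P^2)=20\pi$ \cite{NP} and $\Lambda_3(\R P^2)=28\pi$ \cite{Ka2}, without any existence theory for maximal metrics.
\item The assumption $k\le3$ enters only through Proposition \ref{prop-linear}. We do not know whether that proposition holds for $k\geq4$.
\end{enumerate}
\end{remark}

\section{Eigenvalues of arbitrary order}

For general $k$ we prove two estimates. The first uses Proposition \ref{prop-even} with a full basis of $V$. The second is a cutting argument which identifies the leading term as $k\to\infty$.

\subsection{An explicit bound}

The proof combines a variant of the balanced bases of Bourguignon, Li and Yau \cite{BLY} with the averaging argument of Kr\"oger \cite{Kr}.

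\begin{theorem}\label{thm-all}
For all integers $n>k\geq1$,
\[
\Lambda_k(N_h)\le\frac{2\pi n\,(2n+h-2)}{n-k}.
\]
In particular, $\Lambda_k(N_h)\le16\pi k+4\pi(h-2)$ and $\Lambda_1(N_h)\le2\pi h+O(\sqrt h)$.
\end{theorem}

\begin{proof}
Take $V$ from Proposition \ref{prop-bundle}. Among the adapted bases of $V$ with $\det\int U=1$, choose one which minimizes $E=\int\rho^2$. It exists because a bound on $E$ bounds the $L^2$ norms of the sections.

The form $B(s,t)=\int\rho\langle s,t\rangle$ is compatible, and so is the inner product which makes our basis orthonormal. Hence a unitary change to another adapted basis diagonalizes $B$. It changes neither $\rho$ nor the determinant. Now multiply $s_{2j-1}$ and $s_{2j}$ by $e^{\varepsilon a_j}$, where $a_j\in\R$ and $\sum a_j=0$. Differentiating $E$ at $\varepsilon=0$ gives $\sum_ja_jB(s_{2j},s_{2j})=0$. So all diagonal entries of $B$ are equal. Their sum is $E$, and therefore
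\[
B(s_p,s_q)=\frac{E}{2n}\,\delta_{pq}.
\]

Let $\varphi$ be a real invariant function with $\int\varphi^2=1$. Apply Bessel's inequality for the product $\int\rho\langle\cdot,\cdot\rangle$ to the sections $\varphi s_p/\rho$, which are defined off the finite zero set of $\rho$. This gives
\[
\Big|\int\varphi P\Big|^2=\sum_{p,q}\Big|\int\varphi\langle s_p,s_q\rangle\Big|^2\le\frac{E}{2n}\sum_p\int\frac{\varphi^2|s_p|^2}{\rho}=\frac{E}{2n}.
\]
Expand $P$ in eigenfunctions $\varphi_j$ of $M$, now orthonormal on $\Sigma$. By \eqref{eq-even},
\[
bE\geq\int|\dd P|^2\geq\lambda_k\Big(\int|P|^2-\sum_{j<k}\Big|\int\varphi_jP\Big|^2\Big)\geq\lambda_k\,\frac E2\Big(1-\frac kn\Big).
\]
Together with \eqref{eq-db} this is the first claim. For the other two, take $n=2k$, and take $k=1$, $n=1+\lceil\sqrt{h/2}\,\rceil$, respectively.
\end{proof}

Bounds which are additive in $k$ and the genus, with unspecified constants, go back to Hassannezhad \cite{Ha} in the orientable case.

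\subsection{The asymptotic value}

\begin{lemma}\label{lem-collar}
For $h\geq2$ there are $\ell>0$ and $Q\in\mathbb N$, depending only on $h$, with the following property. For every conformal structure, $N_h$ contains at most $Q$ disjoint conformal copies of $[-\ell,\ell]\times(\R/2\pi\mathbb Z)$ whose middle circles cut it into planar surfaces and M\"obius bands.
\end{lemma}

\begin{proof}
A Klein bottle is conformally the quotient of $\R^2$ by $(x,y)\mapsto(x+\alpha,-y)$ and $(x,y)\mapsto(x,y+\beta)$ for some $\alpha,\beta>0$. If $\beta\geq\alpha$, use the cylinder $0<y<\beta/2$, which separates two M\"obius bands. Otherwise use the cylinder $0<x<\alpha$, whose middle circle cuts $\K$ into an annulus. In both cases the ratio of height to circumference is at least $1/4$.

For $h\geq3$ give $\Sigma$ its hyperbolic metric. By Buser and Sepp\"al\"a \cite{BS}, it has a $\mu$-invariant decomposition into pairs of pants along geodesics whose lengths are bounded in terms of $h$. No pair of pants is invariant, since $\mu$ acts freely and a pair of pants has odd Euler characteristic. By the collar theorem \cite[Theorem 4.1.1]{Bu}, these geodesics have disjoint collars whose moduli are bounded below in terms of $h$.

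Each collar projects to a cylinder or to a M\"obius band in $M$. In the second case we use the cylinder obtained by deleting the core of the band. Suitable subcylinders of these cylinders have the required property.
\end{proof}

\begin{theorem}\label{thm-asymptotic}
For each $h$ there is a constant $C_h$ such that, for all $k\geq\max(h,2)$,
\[
8\pi k+4\pi h\le\Lambda_k(N_h)\le8\pi k+C_h\sqrt{k\log k}.
\]
\end{theorem}

\begin{proof}
The lower bound is Lemma \ref{lem-lower}. For the upper bound we use the theorems of \cite{KNPP1} and \cite{Ka2}, which imply
\begin{equation}\label{eq-known}
\lambda_j\cdot\mathrm{Area}\le8\pi j+4\pi\qquad(j\geq0)
\end{equation}
for every metric on $S^2$ or $\R P^2$. In particular we may assume $h\geq2$.

Inequality \eqref{eq-known} remains true for the min-max eigenvalues when the area form is multiplied by a bounded density $w\geq0$ with positive integral. Indeed, approximate $w$ in $L^1$ by uniformly bounded smooth positive densities. The first $j+1$ normalized eigenfunctions stay bounded in $H^1$, so a subsequence converges weakly in $H^1$ and strongly in $L^4$. The limits are orthonormal for $w$, and the Dirichlet integral is lower semicontinuous.

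Scale $g$ so that $\lambda_k=1$. Fix integers $m\geq2$ and $K\geq1$, set $\delta=\ell/m$, and let $0<\sigma<\tanh(K\delta)$. Divide each cylinder of Lemma \ref{lem-collar} into $m$ subcylinders of height $2\delta$, and remove one of least $g$-area. What remains has at most $2Q$ boundary circles and at most $2Q$ components $\Omega_i$. Their areas $A_i$ satisfy $\sum A_i\geq(1-1/m)A$.

Attach a unit disc to each boundary circle, using the cylinder coordinate. This turns $\Omega_i$ into a conformal sphere or projective plane $\hat\Omega_i$. Apply \eqref{eq-known} on $\hat\Omega_i$ to the area measure of $\Omega_i$. We obtain a space $\mathcal E_i\subset H^1(\hat\Omega_i)$ of dimension at least $\frac{\sigma A_i}{8\pi}-\frac12$ on which
\[
\int_{\hat\Omega_i}|\dd u|^2\le\sigma\int_{\Omega_i}u^2 .
\]
By this inequality, restriction to $\Omega_i$ is injective on $\mathcal E_i$.

Consider those $u\in\bigoplus_i\mathcal E_i$ whose Fourier coefficients $u_\nu$ on every boundary circle vanish for $|\nu|<K$. These are at most $2Q(2K-1)$ real linear conditions. Extend $u$ from $\bigcup\Omega_i$ to $M$, harmonically on each half of each removed subcylinder and with value zero on its middle circle. The Dirichlet integral over such a half is
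\[
2\pi\sum_{|\nu|\geq K}|\nu|\coth(|\nu|\delta)\,|u_\nu|^2 ,
\]
while that of $u$ over the corresponding disc is at least $2\pi\sum|\nu||u_\nu|^2$. So the Rayleigh quotient of the extension is at most $\sigma\coth(K\delta)<1=\lambda_k$. The space of these extensions therefore has dimension at most $k$. Letting $\sigma\to\tanh(K\delta)$, we find
\[
\tanh(K\delta)\Big(1-\frac1m\Big)\frac{A}{8\pi}\le k+4QK .
\]
Finally take $m=\lceil\sqrt{k/\log k}\,\rceil$ and $K=\lceil m\log k/\ell\rceil$. Then $\tanh(K\delta)\geq1-2k^{-2}$, and $\lambda_kA=A\le8\pi k+C_h\sqrt{k\log k}$.
\end{proof}

\section{Appendix A: Proof of Proposition \ref{prop-linear}}

We use $T_0$ as the inner product and write $T_j(s,t)=T_0(X_js,t)$. Compatibility means that the self-adjoint operator $X_j$ commutes with $J$. Thus $X_j$ is a quaternionic Hermitian matrix of size $k+1$. Its eigenvalues are counted with quaternionic multiplicity.

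\begin{proof}
For $k=1$ take $W=V$.

For $k=2$ choose an orthonormal basis $v_1,Jv_1,v_2,Jv_2,v_3,Jv_3$ with $X_1v_j=a_jv_j$ and $a_1\geq a_2\geq a_3$. Choose $\vartheta$ with $a_1\cos^2\vartheta+a_3\sin^2\vartheta=a_2$, and set $w=\cos\vartheta\,v_1+\sin\vartheta\,v_3$. Then $T_1=a_2T_0$ on the span of $v_2,Jv_2,w,Jw$.

Now let $k=3$. For $x\in\R^2$ write $x\cdot X=x_1X_1+x_2X_2$.

\smallskip
{\em Step 1: reduction to generic pairs.} The set of pairs $(X_1,X_2)$ for which $W$ exists is closed, because the Grassmannian is compact. So we may discard a set of measure zero. We assume that
\begin{enumerate}
\item[(a)] $x\cdot X$ has four distinct eigenvalues for every unit vector $x$;
\item[(b)] $X_1$ and $X_2$ have no common eigenvector.
\end{enumerate}
Indeed, the quaternionic Hermitian matrices with a multiple eigenvalue form a finite union of submanifolds of codimension at least $5$, while $x$ varies in a circle. So (a) holds for almost all pairs. If $X_1$ has distinct eigenvalues, (b) fails only for $X_2$ in one of four proper linear subspaces.

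\smallskip
{\em Step 2: there is $c\in\R^2$ such that, with $Y_j=X_j-c_jI$, the operator $x\cdot Y$ is invertible for all $x\neq0$.} This step follows the convexity argument of \cite{LPS}. Let $a_2(\cdot)$ denote the second largest eigenvalue, and set
\[
\kappa(c)=\min_{|x|=1}\big(a_2(x\cdot X)-x\cdot c\big)=\min_{|x|=1}a_2(x\cdot Y).
\]
This function is continuous and tends to $-\infty$ as $|c|\to\infty$. Let $c$ be a maximum point. The origin lies in the convex hull of the compact set of minimizing directions $x$. Otherwise some vector would have negative product with all of them, and moving $c$ along it would increase $\kappa$. By Carath\'eodory's theorem, there are distinct minimizing directions $x^1,\dots,x^r$, with $r\in\{2,3\}$, and numbers $\alpha_j>0$ such that $\sum\alpha_jx^j=0$.

Suppose that $\kappa(c)\le0$. Let $V_j$ be the sum of the eigenspaces of $x^j\cdot Y$ with non-positive eigenvalue. It has quaternionic codimension at most one, so $V'=\bigcap V_j$ has quaternionic dimension at least $4-r$. For $v\in V'$, the numbers $T_0((x^j\cdot Y)v,v)$ are non-positive, and their sum with the weights $\alpha_j$ is zero. Hence they all vanish. Since $v\in V_j$, this forces $(x^j\cdot Y)v=0$ for all $j$.

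If $r=2$, this contradicts (a). If $r=3$, the $x^j$ span $\R^2$, so $Y_1$ and $Y_2$ vanish on $V'\ne0$. This contradicts (b).

Therefore $\kappa(c)>0$. So for $x\ne0$, both $x\cdot Y$ and $-x\cdot Y$ have at least two positive eigenvalues. There are four eigenvalues in all, so $x\cdot Y$ is invertible.

\smallskip
{\em Step 3: a common null subspace.} Set $S_j=T_j-c_jT_0$ for $j=1,2$, and $Z=Y_2^{-1}Y_1$. The complex linear operator $Z$ commutes with $J$ and satisfies $S_1(s,t)=S_2(Zs,t)$. By Step 2 it has no real eigenvalue.

Let $Zv=zv$ with $v\ne0$. In the equation $S_1(v,v)=zS_2(v,v)$ both $S_j(v,v)$ are real, so both vanish. By \eqref{eq-compatible}, $S_1$ and $S_2$ vanish on $W_1=\operatorname{span}_\C(v,Jv)$. This space is invariant under $Z$ and $J$.

Let $W_1^\perp$ be its orthogonal complement for the non-degenerate form $S_2$. It is $J$-invariant, contains $W_1$, and has complex dimension $6$. For $w\in W_1^\perp$ and $t\in W_1$,
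\begin{equation}\label{eq-perp}
S_2(Zw,t)=S_1(w,t)=\overline{S_2(Zt,w)}=0 .
\end{equation}
So $Z$ preserves $W_1^\perp$ and acts on $W_1^\perp/W_1$. Choose $w\in W_1^\perp\setminus W_1$ and $z'\in\C$ with $Zw-z'w\in W_1$. Then $z'$ is an eigenvalue of $Z$, hence is not real, and $S_1(w,w)=z'S_2(w,w)$. As before, $S_1(w,w)=S_2(w,w)=0$.

The space $W=W_1+\operatorname{span}_\C(w,Jw)$ is $J$-invariant and strictly larger than $W_1$, so it has complex dimension $4$. By \eqref{eq-compatible} and \eqref{eq-perp}, both $S_1$ and $S_2$ vanish on it. Thus $T_j=c_jT_0$ on $W$ for $j=1,2$.
\end{proof}

\end{document}
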